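\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\allowdisplaybreaks

\title[Boundary regularity for fully nonlinear nonlocal equations]{Optimal boundary regularity for fully nonlinear nonlocal equations with rough kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
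We determine the boundary behavior of viscosity solutions to nonlocal Bellman and Isaacs equations whose kernels are merely comparable to that of the fractional Laplacian. In $C^{1,\mathrm{Dini}}$ domains, the positive and negative parts of a solution, divided by suitable one-dimensional profiles, are continuous up to the boundary. In $C^{1,\alpha}$ domains these quotients are H\"older continuous. We also obtain the optimal modulus of continuity and a sharp Hopf lemma. The operator need not be convex or translation invariant. Results of this precision were available only for linear operators or for homogeneous kernels.

As a consequence, we confirm the expectation of Ros-Oton and Serra that stable operators form the largest scale invariant class in which $u/d^s$ satisfies a H\"older estimate. By contrast, $C^s$ regularity alone holds in a strictly larger scale invariant class.
\end{abstract}

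\maketitle

\section{Introduction}

This paper identifies the exact rate at which solutions to fully nonlinear nonlocal equations vanish at the boundary, in the ellipticity class of Caffarelli and Silvestre \cite{CS09}. For $n\ge1$ and $s\in(0,1)$ we consider \emph{Isaacs operators}
\begin{equation}\label{eq:I}
Iu(x)=\inf_i\sup_j\int_{\R^n}\big(u(x+y)+u(x-y)-2u(x)\big)\frac{a_{ij}(x,y)}{|y|^{n+2s}}\dd y .
\end{equation}
The index sets are arbitrary, and we allow the order of $\inf$ and $\sup$ to be reversed. The coefficients are Borel functions with
\begin{equation}\label{eq:ell}
0<\lambda\le a_{ij}(x,y)=a_{ij}(x,-y)\le\Lambda .
\end{equation}
No regularity or homogeneity is required in $y$. In the variable $x$ we assume that, for some $\sigma\in(0,1]$,
\begin{equation}\label{eq:hol}
|a_{ij}(x,y)-a_{ij}(x',y)|\le\Lambda|x-x'|^\sigma\qquad\text{for all }x,x'\in B_1,\ y\in\R^n .
\end{equation}
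We study viscosity solutions $u\in C(B_1)\cap L^1_{2s}(\R^n)$ of
\begin{equation}\label{eq:main}
\left\{\begin{aligned}
-F\le Iu&\le F&&\text{in }\Omega\cap B_1,\\
u&=0&&\text{in }B_1\setminus\Omega,
\end{aligned}\right.
\end{equation}
where $F\ge0$ is a constant. This includes equations with a bounded source term or with bounded running costs. Throughout, $d(x)=\dist(x,\R^n\setminus\Omega)$.

\subsection{Scale invariant classes}

Let $\cL_0$ be the class of linear translation invariant operators of the form \eqref{eq:I}, \eqref{eq:ell}. Let $\cL_*\subset\cL_0$ consist of the \emph{stable} operators, whose coefficient $a(y)$ is homogeneous of degree zero. A class $\cL\subset\cL_0$ is \emph{scale invariant} if it is preserved by $a(y)\mapsto a(ry)$ for all $r>0$. Its extremal operators are $M^+_\cL=\sup_{L\in\cL}L$ and $M^-_\cL=\inf_{L\in\cL}L$, and we abbreviate $M^\pm=M^\pm_{\cL_0}$.

For the fractional Laplacian, $u/d^s$ is H\"older continuous up to the boundary \cite{RS14,Gr15}. Ros-Oton and Serra \cite{RS16,RS17} extended this to fully nonlinear equations that are elliptic with respect to $\cL_*$, obtaining a nonlocal version of Krylov's theorem \cite{Kry83}. They also showed that the result fails for $\cL_0$. If $\lambda<\Lambda$, there are exponents $\beta_1<s<\beta_2$ with
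\begin{equation}\label{eq:beta}
M^+(x_n)_+^{\beta_1}=0=M^-(x_n)_+^{\beta_2}\qquad\text{in }\{x_n>0\}.
\end{equation}
In the abstract and introduction of \cite{RS16} they state the expectation that $\cL_*$ is the largest scale invariant subclass of $\cL_0$ for which their result holds. We prove that this is so.

\begin{theorem}\label{thm:class}
Let $\cL\subset\cL_0$ be nonempty and scale invariant. The following are equivalent.
\begin{itemize}
\item[(i)] $\cL\subset\cL_*$.
\item[(ii)] The solutions of $M^+_\cL u_1=-1$ and $M^-_\cL u_2=-1$ in $B_1$ that vanish outside $B_1$ are comparable to each other.
\item[(iii)] There are $\eps,C>0$ such that
\[
\|u/(x\cdot\nu)^s\|_{C^\eps(B_{1/2}\cap\{x\cdot\nu>0\})}\le C\|u\|_{L^\infty(\R^n)}
\]
for all $L\in\cL$, all $\nu\in\mathbb S^{n-1}$, and all bounded $u\in C(\R^n)$ with $Lu=0$ in $B_1\cap\{x\cdot\nu>0\}$ and $u=0$ in $\{x\cdot\nu\le0\}$.
\end{itemize}
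\end{theorem}

That (i) implies (ii) and (iii) is known from \cite{RS16}, and the new content lies in the converses. Condition (iii) involves only linear homogeneous equations and flat boundaries, so it is much weaker than the estimates of \cite{RS16}. By (ii), outside $\cL_*$ solutions cannot all be comparable to $d^s$, or to any other single function.

\subsection{Optimal boundary regularity}

The interior theory for $\cL_0$ is well developed \cite{CS09,CS11a,CS11b,Ser15,FR24}. At the boundary, there has been much recent progress for \emph{linear} equations. Ros-Oton and Weidner \cite{RW24} proved $C^s$ regularity and a boundary expansion for all $L\in\cL_0$ in $C^{1,\alpha}$ domains. Kim and Weidner \cite{KW24} treated divergence form operators with H\"older coefficients. Grube and Ros-Oton \cite{GR26} allowed singular L\'evy measures, in $C^{1,\omega}$ domains with $\int_0^1\omega(t)^s\dd t/t<\infty$. For stable operators the Dini condition on $\omega$ is sufficient and cannot be weakened \cite{Gr24,ChSo}.

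In all these works solutions are comparable to $d^s$. For nonlinear equations in $\cL_0$ this is false by \eqref{eq:beta}. To our knowledge, what was known in that case are non-sharp power bounds at the boundary \cite{CS11a,FR24} and the boundary Harnack principle \cite{RS19}, which compares solutions with each other but does not identify their decay.

\begin{question}\label{q}
Is there a fine boundary regularity theory for fully nonlinear equations in the class $\cL_0$, and what takes the place of $d^s$?
\end{question}

The answer is given in terms of half-space solutions. We show that for every translation invariant Isaacs operator $J$ and every $\nu\in\mathbb S^{n-1}$ there is exactly one nonnegative $B\in C(\R^n)\cap L^1_{2s}(\R^n)$ with
\begin{equation}\label{eq:half}
JB=0\ \text{ in }\{x\cdot\nu>0\},\qquad B=0\ \text{ in }\{x\cdot\nu\le0\},\qquad B(\nu)=1 .
\end{equation}
It has the form $B(x)=b_{J,\nu}(x\cdot\nu)$, and we call $b_{J,\nu}$ the \emph{profile} of $(J,\nu)$.

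Our results are local and invariant under rotations, so we take
\begin{equation}\label{eq:dom}
\Omega=\{x_n>\varphi(x')\},\qquad\varphi(0)=0,\qquad|\nabla\varphi(x')-\nabla\varphi(y')|\le\omega(|x'-y'|),
\end{equation}
where $\omega$ is nondecreasing and $\int_0^1\omega(t)\dd t/t<\infty$. Let $\nu(x)$ be the inner unit normal at $(x',\varphi(x'))$. Let $I_x$ be the translation invariant operator with coefficients $a_{ij}(x,\cdot)$, and let $\tilde Iu=-I(-u)$. For $x\in B_1$ we define
\[
b_x^+=b_{I_x,\nu(x)},\qquad b_x^-=b_{\tilde I_x,\nu(x)},\qquad\psi^\pm(x)=b^\pm_x(d(x)).
\]
The next theorem answers Question \ref{q}.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:I}--\eqref{eq:hol} and \eqref{eq:dom}. Let $u$ solve \eqref{eq:main}, and put $S=\|u\|_{L^1_{2s}(\R^n)}+F$.
\begin{itemize}
\item[(a)] The quotients $u^+/\psi^+$ and $u^-/\psi^-$ extend continuously to $\overline{\Omega\cap B_{1/2}}$ and are bounded there by $CS$. If $\omega(t)=C't^\alpha$ for some $\alpha>0$, then
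\[
\|u^+/\psi^+\|_{C^\eps(\overline{\Omega\cap B_{1/2}})}+\|u^-/\psi^-\|_{C^\eps(\overline{\Omega\cap B_{1/2}})}\le CS .
\]
\item[(b)] With $b^*(r)=\sup\{b_z^+(r),\,b_z^-(r):z\in\partial\Omega\cap B_{3/4}\}$, we have
\[
|u(x)-u(x')|\le CS\,b^*(|x-x'|)\qquad\text{for all }x,x'\in B_{1/2}.
\]
\end{itemize}
The constants $C,\eps>0$ depend only on $n,s,\lambda,\Lambda,\sigma,\omega$.
\end{theorem}

These rates are optimal, because of the Hopf lemma in part (b) of the following result.

\begin{theorem}\label{thm:hopf}
Assume \eqref{eq:I}--\eqref{eq:hol} and \eqref{eq:dom}, and let $u\in C(B_1)\cap L^1_{2s}(\R^n)$.
\begin{itemize}
\item[(a)] If $Iu\ge-F$ in $\Omega\cap B_1$ and $u\le0$ in $B_1\setminus\Omega$, then
\[
u\le C\big(\|u^+\|_{L^1_{2s}(\R^n)}+F\big)\psi^+\qquad\text{in }\Omega\cap B_{1/2}.
\]
\item[(b)] If $Iu\le0$ in $\Omega\cap B_1$ and $u\ge0$ in $\R^n$, then
\[
u\ge c\,\|u\|_{L^1_{2s}(\R^n)}\,\psi^+\qquad\text{in }\Omega\cap B_{1/2}.
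\]
\end{itemize}
The constants $C,c>0$ depend only on $n,s,\lambda,\Lambda,\sigma,\omega$.
\end{theorem}

Some features of these theorems deserve mention.
\begin{itemize}
\item Two profiles are needed, since positive and negative solutions in general vanish at different rates. Nevertheless, both quotients are continuous, also at boundary points where $u$ changes sign.
\item The rate depends on the boundary point through the coefficients and through the normal. It need not be given by a power.
\item The operator need not be convex, and no comparison principle for $I$ is used. The condition on the domain is the one that is already sharp for linear stable operators.
\end{itemize}
In contrast to \cite{RS16}, our constants are not uniform as $s\to1$, and the exponent $\eps$ is small.

For dilation invariant operators the profiles are powers.

\begin{corollary}\label{cor:pucci}
Let $I,\Omega,u$ be as in Theorem \ref{thm:main}. Then $u\in C^{\beta_1}(B_{1/2})$. If every $I_x$ commutes with dilations, then $\psi^\pm(x)=d(x)^{\beta^\pm(x)}$ for continuous functions $\beta^\pm$ with values in $[\beta_1,\beta_2]$. For $I=M^+$, the functions
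\[
u^+/d^{\beta_1}\qquad\text{and}\qquad u^-/d^{\beta_2}
\]
are continuous up to the boundary, and H\"older continuous if $\Omega$ is $C^{1,\alpha}$.
\end{corollary}

Applied to $M^\pm$, Theorem \ref{thm:hopf} also gives the sharp bounds $d^{\beta_1}$ and $d^{\beta_2}$ for equations that are only measurable in $x$. Finally, Theorem \ref{thm:class} has no analogue for $C^s$ regularity. The following condition defines a scale invariant class that is strictly larger than $\cL_*$ when $\lambda<\Lambda$.

\begin{corollary}\label{cor:mono}
In Theorem \ref{thm:main}, assume that $r\mapsto a_{ij}(x,ry)$ is nonincreasing on $(0,\infty)$ for all $i,j,x,y$. Then $\|u\|_{C^s(B_{1/2})}\le CS$.
\end{corollary}

\subsection{Strategy of the proof}

At a boundary point we compare $u$, scale by scale, with multiples of the half-space solution $B$ of the frozen operator. We use two techniques developed in \cite{KW24} for linear equations in divergence form. One is an excess decay iteration, including tails, relative to the barrier of the frozen operator. The other is the gluing of these barriers into one function by a quantitative closeness estimate. The energy methods of \cite{KW24} are not available here, and the growth rate of $B$ is not known in advance.

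\subsubsection{Freezing}
We cannot apply $I$ to $B$ pointwise, and $B$ vanishes on the wrong set. We therefore shift $B$ by a multiple of the flatness $\delta$ of the boundary and regularize it by an inf- or sup-convolution \cite{Jen88}. Shifted half-space solutions are also used in \cite{GR26}. The key observation is that both operations cost only $O(\delta)$ in a weighted $L^1$ norm, because the profile is monotone, whereas the cost in $L^\infty$ is a fractional power of $\delta$. A nonlocal positivity lemma converts $L^1$ information back into pointwise inequalities. This is why the Dini condition suffices.

\subsubsection{Iteration}
Since $I$ is nonlinear, $u-AB$ satisfies only extremal inequalities. We trap $u^+$ between two multiples of $B$ and reduce the gap, in the spirit of \cite{Kry83,RS16}. The negative part of $u$ may be much larger than $B$, so it cannot be treated as an error. Instead we show that, when it is significant, it improves the upper bound.

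\subsubsection{Closeness of profiles}
We apply the same iteration to one half-space solution, viewed as an approximate solution of a nearby half-space problem. This gives uniqueness of the profile and its continuous dependence on $(J,\nu)$. Theorem \ref{thm:class} then reduces to a convolution equation on the line, which we solve by computing a Mellin transform.

\subsection{Outline}
Section \ref{sec:pre} contains the positivity lemma and an interior estimate. Profiles are constructed in Section \ref{sec:profile}, and the freezing estimate is proved in Section \ref{sec:freeze}. We run the iteration in Section \ref{sec:iter} and deduce Theorems \ref{thm:main} and \ref{thm:hopf} in Section \ref{sec:main}. Section \ref{sec:class} proves Theorem \ref{thm:class} and the corollaries.

\section{Preliminaries}\label{sec:pre}

Here we fix notation and collect the tools used later. Unless stated otherwise, constants are \emph{universal}, meaning that they depend only on $n,s,\lambda,\Lambda$.

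\subsection{Viscosity solutions}

Put $\mathrm d\mu(y)=|y|^{-n-2s}\dd y$ and $\D v(x,y)=v(x+y)+v(x-y)-2v(x)$. For $X\in L^1(\mu)$ we write
\[
I_x[X]=\inf_i\sup_j\int Xa_{ij}(x,\cdot)\dd\mu,\qquad M^+[X]=\int(\Lambda X^+-\lambda X^-)\dd\mu,
\]
and $M^-[X]=-M^+[-X]$. Thus $Iv(x)=I_x[\D v(x,\cdot)]$. These functionals are monotone and positively homogeneous, $M^-$ is superadditive, and
\begin{equation}\label{eq:ellip}
M^-[X-Y]\le I_x[X]-I_x[Y]\le M^+[X-Y].
\end{equation}
Taking $Y=0$ we get
\begin{equation}\label{eq:abs}
\int|X|\dd\mu\le C\int X^-\dd\mu+C(I_x[X])^+,\qquad\int|X|\dd\mu\le C\int X^+\dd\mu+C(I_x[X])^- .
\end{equation}
We use the norms
\[
\|v\|_r=r^{2s}\int_{\R^n}\frac{|v(y)|}{(r+|y|)^{n+2s}}\dd y=\|v(r\,\cdot)\|_1 .
\]
The space $L^1_{2s}(\R^n)$ consists of the real-valued Borel functions with $\|v\|_{L^1_{2s}(\R^n)}:=\|v\|_1<\infty$.

A function is \emph{touched from above} at $x$ if some $C^2$ function lies above it near $x$ and agrees with it at $x$. Let $v\in L^1_{2s}(\R^n)$ be continuous in an open set $U$. Then $Iv\ge-F$ holds in $U$ in the viscosity sense if and only if
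\[
\D v(x,\cdot)\in L^1(\mu)\qquad\text{and}\qquad I_x[\D v(x,\cdot)]\ge-F
\]
at every $x\in U$ at which $v$ is touched from above. This follows by shrinking the neighborhood in which the test function is used, see \cite[Lemma 3.3]{CS09}. Supersolutions are characterized in the same way. The function $v(r\,\cdot)$ solves the corresponding inequality with coefficients $a_{ij}(rx,ry)$ and constant $r^{2s}F$.

We need three standard facts about a translation invariant Isaacs operator $J$, a ball $U$, and a constant $f$. See \cite[Section 5]{CS09}, \cite{CS11a,Mou17}, and \cite[Section 3.2]{FR24}.
\begin{itemize}
\item[(V1)] For bounded $g\in C(\R^n)$ there is $w\in C(\R^n)$ with $Jw=f$ in $U$ and $w=g$ outside $U$.
\item[(V2)] If $v,w\in C(\R^n)$ are bounded and $Jv\ge f\ge Jw$ in $U$, then $M^+(v-w)\ge0$ in $U$. If also $v\le w$ outside $U$, then $v\le w$ in $\R^n$.
\item[(V3)] A limit of solutions, locally uniform in $U$ and in $L^1_{2s}(\R^n)$, is a solution.
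\end{itemize}

\subsection{One-dimensional functions}

For a coefficient $a$ and a unit vector $\nu$, Fubini's theorem gives
\begin{equation}\label{eq:1d}
\begin{gathered}
\int_{\R^n}X(y\cdot\nu)a(y)\dd\mu(y)=\int_\R X(h)\frac{a^\nu(h)}{|h|^{1+2s}}\dd h,\\
a^\nu(h)=|h|^{1+2s}\int_{\{y\cdot\nu=h\}}\frac{a(y)}{|y|^{n+2s}}\dd\mathcal H^{n-1}(y).
\end{gathered}
\end{equation}
Here $a^\nu$ is even and $c_{n,s}\lambda\le a^\nu\le c_{n,s}\Lambda$. Hence a translation invariant Isaacs operator acts on functions of $x\cdot\nu$ as a one-dimensional Isaacs operator.

Let $\mathsf p_\beta(t)=t_+^\beta$ for $0<\beta<2s$. In dimension one, $M^\pm\mathsf p_\beta(t)=c^\pm(\beta)t^{\beta-2s}$ for $t>0$, where $c^\pm$ is continuous. For each $h\ne0$ the quantity $\D\mathsf p_\beta(1,h)/\beta$ is strictly increasing in $\beta$, and so is $c^\pm(\beta)/\beta$. Moreover, $c^\pm(\beta)<0$ for small $\beta$. For $\beta$ close to $\min\{1,2s\}$ we have $c^\pm(\beta)>0$, by convexity of $\mathsf p_1$ if $2s>1$ and by divergence of the integral at infinity otherwise. Since $\mathsf p_s$ is $s$-harmonic in $(0,\infty)$, we conclude that the exponents in \eqref{eq:beta} are unique, that
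\[
0<\beta_1\le s\le\beta_2<\min\{1,2s\},
\]
and that
\begin{equation}\label{eq:root}
\int_0^\infty\D\mathsf p_\beta(1,h)\,h^{-1-2s}\dd h=0\quad\Longleftrightarrow\quad\beta=s .
\end{equation}
We set $\gamma=2s-\beta_2>0$.

\subsection{A positivity lemma}

Part (a) of the next lemma is a form of \cite[Theorem 5.1]{CS11b}, and versions of part (b) appear in \cite{CRS17,RS19}. We include the short proof.

\begin{lemma}\label{lem:pos}
Let $v\in C(B_r)\cap L^1_{2s}(\R^n)$ satisfy $M^-v\le F$ in $B_r\cap\{v<0\}$, and put $E=\|v^-\|_r+Fr^{2s}$. There is a universal $C_0$ such that:
\begin{itemize}
\item[(a)] $v\ge-C_0E$ in $B_{3r/4}$;
\item[(b)] if $\|v^+\|_r\ge C_0E$, then $v\ge0$ in $B_{r/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $r=1$ and $E>0$.

(a) Let $\xi(x)=((7/8)^2-|x|^2)^n$ and $m=\max_{\overline B_{7/8}}\xi v^-$. Suppose that $m>0$ is attained at $x_0$. Put $H=v^-(x_0)$ and $\rho=(7/8-|x_0|)/2$. The function $-m/\xi$ touches $v$ from below at $x_0$, and its Hessian is bounded by $CH\rho^{-2}$ in $B_\rho(x_0)$.

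Let $\tau\in(0,1)$. For $|y|<\tau\rho$ we have $\D v(x_0,y)\ge-CH\rho^{-2}|y|^2$. For all other $y$ we use $\D v(x_0,y)\ge2H-v^-(x_0+y)-v^-(x_0-y)$. By superadditivity,
\[
F\ge M^-v(x_0)\ge(c\tau^{-2s}-C\tau^{2-2s})H\rho^{-2s}-C(\tau\rho)^{-n-2s}\|v^-\|_1 .
\]
Fixing $\tau$ small gives $m\le CH\rho^n\le CE$.

(b) By (a), $v\ge-C'E$ in $B_{3/4}$. Let $\zeta$ be smooth, with $0\le\zeta\le1$, $\zeta=0$ in $B_{1/2}$, and $\zeta=1$ outside $B_{5/8}$. Suppose that $v<0$ somewhere in $B_{1/2}$. Then $v+C'E\zeta$ has a negative minimum $-m$ over $B_{3/4}$ at some $x_1\in B_{5/8}$. The negative function $-m-C'E\zeta$ lies below both $v$ and $-v^-$ in $B_{3/4}$, with equality at $x_1$. Therefore
\[
\D v(x_1,y)\ge v^+(x_1+y)+v^+(x_1-y)-
\begin{cases}CE|y|^2,&|y|<1/8,\\ v^-(x_1+y)+v^-(x_1-y),&|y|\ge1/8.\end{cases}
\]
It follows that $F\ge M^-v(x_1)\ge2\lambda\|v^+\|_1-CE$. This is impossible if $C_0$ is large.
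\end{proof}

\subsection{Interior regularity}

The following estimate is proved by the Ishii--Lions method \cite{IL90,BCI11}.

\begin{lemma}\label{lem:int}
Let $0<\beta<\min\{1,2s\}$ and $r\le1$. Let $I$ satisfy \eqref{eq:ell}, and \eqref{eq:hol} in $B_r$. If $-F\le Iu\le F$ in $B_r$, then
\[
r^\beta[u]_{C^\beta(B_{r/2})}\le C(\|u\|_r+Fr^{2s}),
\]
where $C$ depends also on $\beta$ and $\sigma$.
\end{lemma}

\begin{proof}
Assume $r=1$ and $\|u\|_1+F\le1$. By Lemma \ref{lem:pos}(a), the function $w=u\mathbf 1_{B_{3/4}}$ satisfies $|w|\le C$, and $-C\le Iw\le C$ in $B_{5/8}$. Fix $x_0\in B_{1/2}$. Choose $\zeta\ge0$ with $\|\zeta\|_{C^2(\R^n)}\le C$, $\zeta(x_0)=0$, and $\zeta\ge2\sup|w|$ outside $B_{1/16}(x_0)$. It suffices to show that, for large $N$,
\[
w(x)-w(x')-N|x-x'|^\beta-\zeta(x)\le0\qquad\text{for all }x,x'\in\R^n .
\]
Otherwise this function has a positive maximum at some $x,x'\in B_{5/8}$, and $e=x-x'$ satisfies $0<|e|^\beta\le C/N$. Then $w$ is touched from above at $x$ and from below at $x'$. Put
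\[
X=\D w(x,\cdot),\quad Y=\D w(x',\cdot),\quad Z=\D(|\cdot|^\beta)(e,\cdot),\quad W=\D\zeta(x,\cdot).
\]
Varying both points together, and then each one separately, we find
\[
X-Y\le W,\qquad X\le NZ+W,\qquad-Y\le NZ .
\]
Hence $X-Y\le W-2NZ^-$. By scaling, $\int Z^\pm\dd\mu=c_\pm|e|^{\beta-2s}$. Here $c_\pm<\infty$ since $\beta<2s$, and $c_->0$ since $\beta<1$. By \eqref{eq:abs}, $\int|Y|\dd\mu\le CN|e|^{\beta-2s}$. Thus
\[
-C\le I_x[X]-I_{x'}[Y]\le M^+[X-Y]+\Lambda|e|^\sigma\!\int|Y|\dd\mu\le C-(c-C|e|^\sigma)N|e|^{\beta-2s},
\]
which is false for large $N$.
\end{proof}

\section{Half-space profiles}\label{sec:profile}

In this section we construct a solution of \eqref{eq:half}. Its uniqueness is proved in Proposition \ref{prop:close}. Until then, a profile is any function with the properties listed below.

\begin{proposition}\label{prop:profile}
Let $J$ be a translation invariant Isaacs operator and $\nu\in\mathbb S^{n-1}$. There is a nondecreasing $b\in C(\R)$ such that $B(x)=b(x\cdot\nu)$ solves \eqref{eq:half} and, for $0<t\le T$,
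\begin{gather}
c\,(t/T)^{\beta_2}\le b(t)/b(T)\le C(t/T)^{\beta_1},\label{eq:growth}\\
\log\big(b(T)/b(t)\big)\le C\log(T/t).\label{eq:lip}
\end{gather}
Moreover, $cb(r)\le\|B\|_r\le Cb(r)$ for all $r>0$, and for $0<\delta\le1$,
\begin{equation}\label{eq:shift}
\|b(x\cdot\nu+2\delta r)-b(x\cdot\nu-2\delta r)\|_r\le C\delta\,b(r).
\end{equation}
\end{proposition}

Note that $b(r\,\cdot)/b(r)$ is then a profile of the operator with coefficients $a_{ij}(ry)$, with the same constants.

\begin{proof}
By \eqref{eq:1d} we may work in dimension one. For $R\ge4$, let $w=w_R$ solve
\begin{equation}\label{eq:wR}
Jw=0\ \text{ in }(0,R),\qquad w=0\ \text{ in }(-\infty,0],\qquad w=1\ \text{ in }[R,\infty).
\end{equation}
By (V2), applied to constants and to translates of $w$, we have $0\le w\le1$ and $w$ is nondecreasing.

\emph{Step 1: Growth.} For $A\ge0$, both $v=A\mathsf p_{\beta_1}-w$ and $v=w-A\mathsf p_{\beta_2}$ satisfy $M^-v\le0$ in $(0,R)$ and vanish in $(-\infty,0]$. Let $r\le R$. Lemma \ref{lem:pos}(b) applies to the first function if $A\|\mathsf p_{\beta_1}\|_r=(C_0+1)\|w\|_r$, and to the second if $(C_0+1)A\|\mathsf p_{\beta_2}\|_r=\|w\|_r$. This gives
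\[
c\|w\|_r(t/r)^{\beta_2}\le w(t)\le C\|w\|_r(t/r)^{\beta_1}\qquad\text{for }0<t\le r/2 .
\]
In particular, $w(r/2)$ is comparable to $\|w\|_r$. Hence $w$ satisfies \eqref{eq:growth} for $T\le R/2$, and $w(R/2)\ge c$. As $w\le1$, we obtain
\begin{equation}\label{eq:wgrowth}
w(t)\le Cw(T)(1+t/T)^{\beta_2}\qquad\text{for all }t\ge0,\ 0<T\le R/2 .
\end{equation}

\emph{Step 2: Increments.} By monotonicity, $\int_{-\rho}^\rho(w(t+h)-w(t))\dd t\le hw(\rho+h)$ for $\rho,h>0$. We use this with $\rho=2^kT$ and sum over $k\ge0$. By \eqref{eq:wgrowth},
\begin{equation}\label{eq:incr}
\|w(\cdot+h)-w\|_T\le C\frac hT\,w(T)\qquad\text{for }0<h\le4T,\ T\le R/2 .
\end{equation}
Now let $h\le T\le R/4$. By (V2), $M^-(w-w(\cdot+h))\le0$ in $(0,2T)$. Lemma \ref{lem:pos}(a) in this interval and \eqref{eq:incr} give $w(T+h)-w(T)\le C(h/T)w(T)$. So $w$ satisfies \eqref{eq:lip} for $T\le R/4$.

\emph{Step 3: The limit.} Along a sequence $R\to\infty$, the functions $w_R/w_R(1)$ converge locally uniformly in $\R$. By \eqref{eq:wgrowth} they also converge in $L^1_{2s}(\R)$. The limit $b$ solves \eqref{eq:half} by (V3), and it satisfies \eqref{eq:growth}, \eqref{eq:lip}, and \eqref{eq:incr}. The integral of $(r+|y|)^{-n-2s}$ over $\{y\cdot\nu=t\}$ is comparable to $(r+|t|)^{-1-2s}$. Therefore the last two claims follow from \eqref{eq:growth} and \eqref{eq:incr}.
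\end{proof}

\section{Freezing estimates}\label{sec:freeze}

In this section and the next, we fix a translation invariant Isaacs operator $J$ with coefficients $\bar a_{ij}(y)$, a unit vector $\nu$, and a profile $b$, and we put $B(x)=b(x\cdot\nu)$. The operator $I$ satisfies \eqref{eq:ell} and has the same index sets and the same order of $\inf$ and $\sup$ as $J$. The set $\Omega$ is open.

\begin{definition}
Let $0<\delta\le1$. We say that $(I,\Omega)$ is \emph{$\delta$-close to $(J,\nu)$ at scale $r$} if $|a_{ij}(x,y)-\bar a_{ij}(y)|\le\Lambda\delta^3$ for all $i,j,y$ and all $x\in B_r$, and
\[
B_r\cap\{x\cdot\nu>\delta r\}\subset\Omega\cap B_r\subset\{x\cdot\nu>-\delta r\}.
\]
\end{definition}

For $u\in L^1_{2s}(\R^n)$ and $A\ge0$ we introduce the one-sided excess functionals
\[
P_r(A)=\frac{\|(u-AB)^+\|_r}{\|B\|_r},\qquad Q_r(A)=\frac{\|(AB-u)^+\|_r}{\|B\|_r},
\]
and the mean $m_r=P_r(0)-Q_r(0)$. The function $P_r$ is nonincreasing, $Q_r$ is nondecreasing, both are $1$-Lipschitz, and
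\begin{equation}\label{eq:PQ}
Q_r(A)-P_r(A)=A-m_r .
\end{equation}

\begin{lemma}\label{lem:freeze}
There is a universal $C_1\ge1$ with the following property. Let $(I,\Omega)$ be $\delta$-close to $(J,\nu)$ at a scale $r\le1$. Let $u\in C(B_r)\cap L^1_{2s}(\R^n)$, $A\ge0$, and $0<\theta\le1/2$.
\begin{itemize}
\item[(a)] Suppose that $Iu\ge-F$ in $\Omega\cap B_r$, that $u\le0$ in $B_r\setminus\Omega$, and that
\begin{equation}\label{eq:U}
A-m_r\ge C_1\big(P_r(A)+\delta A+Fr^\gamma\big).
\end{equation}
Then $u\le A\,b(x\cdot\nu+2\delta r)$ in $B_{r/2}$, and
\[
P_{\theta r}(A)\le C_1\theta^\gamma P_r(A)+C_1\theta^{-n-1}\delta A .
\]
\item[(b)] Suppose that $Iu\le F$ in $\Omega\cap B_r$, that $u\ge0$ in $B_r\setminus\Omega$, and that
\begin{equation}\label{eq:L}
m_r-A\ge C_1\big(Q_r(A)+\delta A+Fr^\gamma\big).
\end{equation}
Then $u\ge A\,b(x\cdot\nu-2\delta r)$ in $B_{r/2}$, and
\[
Q_{\theta r}(A)\le C_1\theta^\gamma Q_r(A)+C_1\theta^{-n-1}\delta A .
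\]
\end{itemize}
\end{lemma}

\begin{proof}
Replacing $u$ by $u(r\,\cdot)/b(r)$ changes $F$ into $Fr^{2s}/b(r)\le CFr^\gamma$. So we may assume $r=1$. Put $\ell=4b(3)\le C$.

(a) Define the continuous function
\[
\overline b(t)=\min_{|\tau|\le\delta}\big\{b(t+2\delta+\tau)+\ell\tau^2/\delta^2\big\},\qquad\text{so that}\quad b(t+\delta)\le\overline b(t)\le b(t+2\delta).
\]
Let $v(x)=A\overline b(x\cdot\nu)-u(x)$. We claim that
\begin{equation}\label{eq:claim}
M^-v\le F+C\delta A\qquad\text{in }B_1\cap\{v<0\}.
\end{equation}
Suppose that $v$ is touched from below at a point $x$ of this set. Then $u(x)>0$, so $x\in\Omega$ and $t:=x\cdot\nu\in(-\delta,1)$. Let $\tau$ attain the minimum in $\overline b(t)$, and put $t'=t+2\delta+\tau$. Since $\ell\tau^2/\delta^2+b(t')\le b(3)$, we have $|\tau|\le\delta/2$, $t'>0$, and $b(t')\le b(3)$. The definition of $\overline b$ gives
\begin{align}
b(t'+h)&\ge\overline b(t)-\ell(\tau+h)^2/\delta^2&&\text{for }|h|\le\delta/2,\label{eq:t1}\\
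\overline b(t+h)&\le b(t')+\ell(\tau-h)^2/\delta^2&&\text{for }|h|\le\delta/2,\label{eq:t2}\\
\overline b(t+h)&\le b(t'+h)+\ell\tau^2/\delta^2&&\text{for }h\in\R,\label{eq:t3}
\end{align}
with equality at $h=0$ in each line.

Let $Y(y)=\D b(t',y\cdot\nu)$. By \eqref{eq:t1}, $b$ is touched from below at $t'>0$, so $Y\in L^1(\mu)$ and $J[Y]\le0$. By \eqref{eq:t1} and $b\ge0$, we have $Y\ge-C\min\{1,|y|^2/\delta^2\}$. Thus $\int Y^-\dd\mu\le C\delta^{-2}$, and $\int|Y|\dd\mu\le C\delta^{-2}$ by \eqref{eq:abs}. The closeness of the coefficients yields
\[
I_x[Y]\le J[Y]+\Lambda\delta^3\int|Y|\dd\mu\le C\delta .
\]
By \eqref{eq:t2}, $u$ is touched from above at $x$. Hence $X=\D u(x,\cdot)\in L^1(\mu)$ and $I_x[X]\ge-F$. Finally, \eqref{eq:t3} gives $\D v(x,\cdot)\le AY-X$. Since $v$ is touched from below, this shows $\D v(x,\cdot)\in L^1(\mu)$, and by \eqref{eq:ellip},
\[
M^-v(x)\le AI_x[Y]-I_x[X]\le C\delta A+F .
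\]
This proves \eqref{eq:claim}.

By \eqref{eq:shift}, $\|v-(AB-u)\|_1\le C\delta A$. Together with \eqref{eq:PQ}, this gives
\[
\|v^-\|_1\le\|B\|_1P_1(A)+C\delta A,\qquad\|v^+\|_1\ge\|B\|_1(A-m_1)-C\delta A .
\]
If $C_1$ is large, then \eqref{eq:U} and Lemma \ref{lem:pos}(b) imply $v\ge0$ in $B_{1/2}$. This is the pointwise bound.

The ratio of the weights defining $\|\cdot\|_\theta$ and $\|\cdot\|_1$ is at most $\theta^{-n}$ everywhere, and at most $C\theta^{2s}$ outside $B_{1/2}$. Using the pointwise bound and \eqref{eq:shift} in $B_{1/2}$, we obtain
\[
\|(u-AB)^+\|_\theta\le C\theta^{-n}\delta A+C\theta^{2s}\|(u-AB)^+\|_1 .
\]
We conclude by dividing by $\|B\|_\theta\ge c\theta^{\beta_2}\ge c\theta$.

(b) This time we define
\[
\underline b(t)=\max_{|\tau|\le\delta}\big\{b(t-2\delta+\tau)-\ell\tau^2/\delta^2\big\},\qquad\text{so that}\quad b(t-2\delta)\le\underline b(t)\le b(t-\delta),
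\]
and $v(x)=u(x)-A\underline b(x\cdot\nu)$. In $B_1\setminus\Omega$ we have $x\cdot\nu\le\delta$, and hence $v=u\ge0$.

Suppose that $v$ is touched from below at $x\in B_1\cap\{v<0\}\subset\Omega$. Put $t=x\cdot\nu$, let $\tau$ attain the maximum, and put $t'=t-2\delta+\tau\le1$. Again $|\tau|\le\delta/2$. The inequalities \eqref{eq:t1}--\eqref{eq:t3} hold in the reverse direction, with $\underline b$ and $-\ell$ in place of $\overline b$ and $\ell$.

Thus $b$ is touched from above at $t'$. The function $Y(y)=\D b(t',y\cdot\nu)$ satisfies $Y\le C|y|^2/\delta^2$ for $|y|\le\delta/2$, and $Y\le C(1+|y|)^{\beta_2}$ for all $y$. Hence $\int Y^+\dd\mu\le C\delta^{-2}$. Moreover $J[Y]\ge0$, by the equation if $t'>0$ and because $Y\ge0$ if $t'\le0$. As before, we deduce $I_x[Y]\ge-C\delta$.

Also, $u$ is touched from below at $x$, and $\D v(x,\cdot)\le\D u(x,\cdot)-AY$. Therefore \eqref{eq:claim} holds for this $v$ too. The remainder of the proof is that of (a), with $P$ and $Q$ interchanged.
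\end{proof}

\section{Iteration at the boundary}\label{sec:iter}

We now iterate Lemma \ref{lem:freeze}. Fix universal constants $\kappa$, $\vartheta$, and $\theta\in(0,1/2]$ with
\[
\kappa=\frac1{12C_1},\qquad\vartheta=1-\frac{\kappa^2}2,\qquad C_1\theta^\gamma\le\frac{\kappa^3}4 .
\]
Put $C_2=C_1\theta^{-n-1}$ and $r_k=\theta^k$. Let $N\in\N\cup\{\infty\}$, and let $k$ range over the integers with $0\le k\le N$. Our standing assumption is
\begin{equation}\label{eq:H}
(I,\Omega)\text{ is $\delta_k$-close to $(J,\nu)$ at scale $r_k$ for all $k$,}\qquad\sum_k\delta_k\le\delta_* .
\end{equation}
Here $\delta_*\le\theta/64$ is a universal constant, small enough for the proofs below.

\subsection{One-sided bounds}

\begin{proposition}\label{prop:one}
Assume \eqref{eq:H} and let $u\in C(B_1)\cap L^1_{2s}(\R^n)$.
\begin{itemize}
\item[(a)] If $Iu\ge-F$ in $\Omega\cap B_1$ and $u\le0$ in $B_1\setminus\Omega$, then for all $k$,
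\[
u\le C(\|u^+\|_1+F)\,b(x\cdot\nu+2\delta_kr_k)\qquad\text{in }B_{r_k/2}.
\]
\item[(b)] If $Iu\le0$ in $\Omega\cap B_1$ and $u\ge0$ in $\R^n$, then for all $k$,
\[
u\ge c\|u\|_1\,b(x\cdot\nu-2\delta_kr_k)\qquad\text{in }B_{r_k/2}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $S=\|u^+\|_1+F$. We construct $A_k$ satisfying \eqref{eq:U} at scale $r_k$, together with numbers $e_k\ge P_{r_k}(A_k)$. Take $e_0=P_1(0)\le CS$, and let $A_0$ be a large multiple of $S$. Then \eqref{eq:U} holds because $m_1\le e_0$ and $C_1\delta_*\le1/2$. Given $A_k$ and $e_k$, put
\[
e_{k+1}=e_k/4+C_2\delta_kA_k,\qquad\tau_k=4C_1(e_{k+1}+\delta_{k+1}A_k+Fr_{k+1}^\gamma),
\]
and $A_{k+1}=A_k+\tau_k$. Lemma \ref{lem:freeze}(a) gives $P_{r_{k+1}}(A_k)\le e_{k+1}$, and so $m_{r_{k+1}}\le A_k+e_{k+1}$ by \eqref{eq:PQ}. Hence
\[
A_{k+1}-m_{r_{k+1}}\ge\tfrac34\tau_k\ge C_1(e_{k+1}+\delta_{k+1}A_{k+1}+Fr_{k+1}^\gamma),
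\]
which completes the induction. Since $A_k$ is nondecreasing, summation gives first $\sum_{j\le k}e_j\le CS+C\delta_*A_k$ and then $A_k\le CS+C\delta_*A_k$. Thus $A_k\le CS$, and Lemma \ref{lem:freeze}(a) gives the claim.

(b) Define
\[
e_0=1,\qquad e_{k+1}=\kappa^3e_k/2+2C_2\delta_k,\qquad\tau_k=2C_1(e_{k+1}+\delta_{k+1}).
\]
For small $\delta_*$ we have $\tau_k\le1/2$ and $\sum_k\tau_k\le C$. Put $A_0=m_1/(2C_1+1)$ and $A_{k+1}=(1-\tau_k)A_k$. Then $A_k\ge cA_0\ge c\|u\|_1$.

We claim that $Q_{r_k}(A_k)\le e_kA_k$ and that $A_k$ satisfies \eqref{eq:L} at scale $r_k$. For $k=0$ this holds because $u\ge0$. If it holds for $k$, then Lemma \ref{lem:freeze}(b) gives $Q_{r_{k+1}}(A_k)\le e_{k+1}A_k/2$. Hence $Q_{r_{k+1}}(A_{k+1})\le e_{k+1}A_{k+1}$, and by \eqref{eq:PQ},
\[
m_{r_{k+1}}-A_{k+1}\ge(\tau_k-e_{k+1})A_k\ge C_1(e_{k+1}+\delta_{k+1})A_{k+1}.
\]
This proves the claim, and Lemma \ref{lem:freeze}(b) finishes the proof.
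\end{proof}

\subsection{Decay of the oscillation}

The next proposition is the central step. It makes no assumption on the sign of $u$.

\begin{proposition}\label{prop:osc}
Assume \eqref{eq:H}. Let $u$ solve \eqref{eq:main}, and put $S=\|u\|_1+F$. There are numbers $p_k,g_k\in[0,CS]$ such that
\begin{equation}\label{eq:sand}
(p_k-g_k)\,b(x\cdot\nu-2\delta_kr_k)\le u^+\le(p_k+2g_k)\,b(x\cdot\nu+2\delta_kr_k)\quad\text{in }B_{r_k/2},
\end{equation}
and
\begin{equation}\label{eq:gk}
|p_{k+1}-p_k|\le g_k,\qquad g_k\le CS\Big(\vartheta^k+\sum_{j\le k}\vartheta^{k-j}\delta_j\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $K=4C_2\kappa^{-3}$, and assume that $4K\delta_*\le1-\vartheta$. We construct $p_k,g_k\ge0$ such that
\begin{itemize}
\item[(1)] $P_{r_k}(p_k+g_k)\le\kappa^3g_k$;
\item[(2)] $p_k=0$ or $Q_{r_k}(p_k)\le\kappa^3g_k$;
\item[(3)] $K\big(\delta_k(p_k+2g_k)+Fr_k^\gamma\big)\le g_k$.
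\end{itemize}
For $k=0$ we take $p_0=0$ and let $g_0$ be a large multiple of $S$.

\emph{Step 1: Reducing the gap.} Assume (1)--(3) at level $k$, and drop the indices $k$ and $r_k$. By (3), $\delta A+Fr^\gamma\le\kappa^3g$ for all $A\le p+2g$. We shall find $p',A'\in[0,p+2g]$ such that
\begin{equation}\label{eq:step}
\begin{gathered}
|p'-p|\le g,\qquad A'-p'\le\vartheta g,\qquad A'\text{ satisfies \eqref{eq:U} and }P(A')\le g,\\
\text{and either }p'=0,\text{ or }p'\text{ satisfies \eqref{eq:L} and }Q(p')\le g .
\end{gathered}
\end{equation}
Recall that $3C_1\kappa=1/4$.

\emph{Case I: $Q(p)\le\kappa g$ and $m\ge p+g/2$.} Take
\[
p'=p+\kappa g,\qquad A'=p+g+3C_1\kappa^3g .
\]
Then $Q(p')\le2\kappa g$ and $m-p'\ge g/4=3C_1\kappa g$, so $p'$ satisfies \eqref{eq:L}. By (1) and \eqref{eq:PQ}, $m\le p+g+\kappa^3g$. Hence $A'-m\ge2C_1\kappa^3g$, while $P(A')\le\kappa^3g$. So $A'$ satisfies \eqref{eq:U}. Finally, $A'-p'=(1-\kappa+\kappa^2/4)g\le\vartheta g$.

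\emph{Case II: $Q(p)>\kappa g$ or $m<p+g/2$.} Then $p+g-m\ge\kappa g/2$. This is clear under the second condition. Under the first one,
\[
p+g-m=Q(p+g)-P(p+g)\ge(\kappa-\kappa^3)g .
\]
Take
\[
A'=p+g-\kappa^2g,\qquad p'=(p-3C_1\kappa^3g)^+ .
\]
Then $P(A')\le2\kappa^2g$ and $A'-m\ge\kappa g/4=3C_1\kappa^2g$, so $A'$ satisfies \eqref{eq:U}. If $p'>0$, then (2) gives $Q(p')\le\kappa^3g$ and $m\ge p-\kappa^3g$. Hence $m-p'\ge2C_1\kappa^3g$, and $p'$ satisfies \eqref{eq:L}. Finally, $A'-p'\le(1-\kappa^2+\kappa^2/4)g\le\vartheta g$.

\emph{Step 2: The next scale.} Lemma \ref{lem:freeze} and \eqref{eq:step} give \eqref{eq:sand}. If $p'=0$, the lower bound there is trivial, because $p-g\le p'$. By (3) and the choice of $\theta$ and $K$, the lemma also gives
\[
P_{r_{k+1}}(A')\le\kappa^3g_k/2,\qquad\text{and}\qquad Q_{r_{k+1}}(p')\le\kappa^3g_k/2\quad\text{if }p'>0 .
\]
Define $p_{k+1}=p'$ and
\begin{equation}\label{eq:rec}
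g_{k+1}=\vartheta g_k+2K\big(\delta_{k+1}p_{k+1}+Fr_{k+1}^\gamma\big).
\end{equation}
Then $p_{k+1}+g_{k+1}\ge A'$ and $g_{k+1}\ge g_k/2$, so (1) and (2) hold at level $k+1$. Property (3) follows from \eqref{eq:rec} and $4K\delta_*\le1$.

\emph{Step 3: Summation.} Let $G_k=\sum_{j\le k}g_j$. Then $p_j\le G_k$ for $j\le k$. Summing \eqref{eq:rec}, we obtain
\[
G_k\le g_0+(\vartheta+2K\delta_*)G_k+CF .
\]
Hence $p_k,g_k\le G_k\le CS$. Inserting this bound in \eqref{eq:rec} and using $\theta^\gamma\le1/4<\vartheta$, we arrive at \eqref{eq:gk}.
\end{proof}

\subsection{Uniqueness and closeness of profiles}

\begin{proposition}\label{prop:close}
Problem \eqref{eq:half} has only one nonnegative solution in $C(\R^n)\cap L^1_{2s}(\R^n)$. Moreover, let $J'$ be translation invariant, with coefficients that differ from those of $J$ by at most $\Lambda\delta^3$, and let $|\nu-\nu'|\le\delta$. Then
\begin{equation}\label{eq:close}
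\Big|\log\frac{b_{J',\nu'}(t)}{b_{J,\nu}(t)}\Big|\le C\delta\,(1+|\log t|)\qquad\text{for all }t>0 .
\end{equation}
\end{proposition}

\begin{proof}
If $\delta$ is bounded below, \eqref{eq:close} follows from \eqref{eq:growth}. So let $\delta$ be small, and let $u$ be any nonnegative solution of \eqref{eq:half} for $(J',\nu')$. For $\rho>0$ put $\Gamma_\rho=B_\rho\cap\{x\cdot\nu>\rho/8\}$. We claim that
\begin{equation}\label{eq:cone}
\sup_{\Gamma_\rho}u/B\le(1+C\delta)\inf_{\Gamma_\rho}u/B .
\end{equation}
The pair $(J',\{x\cdot\nu'>0\})$ is $\delta$-close to $(J,\nu)$ at every scale. Let $N$ be the least integer with $\vartheta^N\le\delta$. Then $(N+1)\delta\le\delta_*$ for small $\delta$, so \eqref{eq:H} holds with $\delta_k=\delta$. After dilating both operators, we may assume $\rho=r_N/2$.

By \eqref{eq:lip}, $b(x\cdot\nu\pm2\delta r_N)=(1+O(\delta))B(x)$ in $\Gamma_\rho$. Proposition \ref{prop:osc} thus gives $|u/B-p_N|\le C\delta\|u\|_1$ in $\Gamma_\rho$, and Proposition \ref{prop:one}(b) gives $u/B\ge c\|u\|_1$ there. This proves \eqref{eq:cone}.

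If $(J',\nu')=(J,\nu)$, we can let $\delta\to0$ and also apply \eqref{eq:cone} to tangential translates of $u$. Then $u/B$ is locally constant in the half-space, so $u=B$.

In general, we evaluate \eqref{eq:cone} at the points $t\nu'$ with $t\in[\rho/4,\rho/2]$. There $B(t\nu')=(1+O(\delta))b(t)$ by \eqref{eq:lip}. Hence $\log(b_{J',\nu'}/b_{J,\nu})$ oscillates by at most $C\delta$ on every interval $[T,2T]$. It vanishes at $t=1$, and \eqref{eq:close} follows.
\end{proof}

\section{Optimal boundary regularity and Hopf lemma}\label{sec:main}

We turn to Theorems \ref{thm:main} and \ref{thm:hopf}. Constants may now depend also on $\sigma$ and $\omega$. We write $b_x=b_x^+$ and $\psi=\psi^+$, and we put
\[
\delta(r)=\omega(r)+r^{\sigma/3}.
\]
The letter $\eta$ denotes a nondecreasing function with $\eta(0+)=0$ that depends only on $n,s,\lambda,\Lambda,\sigma,\omega$ and may change from line to line. If $\omega(t)=C't^\alpha$, then every $\eta$ below can be taken of the form $Cr^\eps$. By the Dini condition,
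\[
\delta(r)|\log r|\le2\int_r^{\sqrt r}\delta(t)\frac{\dd t}t\le\eta(r)\qquad\text{for }r<1 .
\]

Since $|\nu(x)-\nu(x')|\le\omega(|x-x'|)$, Proposition \ref{prop:close} gives
\begin{equation}\label{eq:bx}
|\log(b_x(t)/b_{x'}(t))|\le C\delta(|x-x'|)(1+|\log t|)\qquad\text{for }x,x'\in B_1,\ t>0 .
\end{equation}
Choose $\rho_0\le1/8$ with $\sum_{k\ge0}\delta(\theta^k\rho_0)\le\delta_*$, and let $z\in\partial\Omega\cap B_{3/4}$. By \eqref{eq:hol} and \eqref{eq:dom}, after moving $z$ to the origin, $(I,\Omega)$ is $\delta(r)$-close to $(I_z,\nu(z))$ at every scale $r\le\rho_0$. So Section \ref{sec:iter} applies to $u(z+\rho_0\,\cdot)$, with $\delta_k=\delta(\theta^k\rho_0)$ and $N=\infty$. Note that $\|u(z+\rho_0\,\cdot)\|_1$ is comparable to $\|u\|_1$, and that $b_z(\rho_0)$ is comparable to $1$.

We use those results in the truncated cone
\[
\mathcal C_z=\{x:\ 0<|x-z|<\rho_0/2,\ \ |x-z|\le2(x-z)\cdot\nu(z)\}.
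\]
For $x\in\mathcal C_z$, put $t=(x-z)\cdot\nu(z)$ and choose $k$ with $\theta^{k+1}\rho_0\le2|x-z|<\theta^k\rho_0$. Then $t\ge\theta^{k+1}\rho_0/4$, and \eqref{eq:lip} gives
\begin{equation}\label{eq:noshift}
b_z(t\pm2\delta_k\theta^k\rho_0)=b_z(t)\exp(O(\delta_k)).
\end{equation}
Put $d_0=\rho_0/2$. If $x\in\Omega\cap B_{5/8}$ and $d(x)<d_0$, then a nearest boundary point $z$ lies in $B_{3/4}$, and $x=z+d(x)\nu(z)\in\mathcal C_z$. By \eqref{eq:bx},
\begin{equation}\label{eq:psi}
|\log(\psi(x)/b_z(d(x)))|\le\eta(d(x)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:hopf}]
At points with $d(x)<d_0$, both claims follow from Proposition \ref{prop:one}, \eqref{eq:noshift}, and \eqref{eq:psi}. If $d(x)\ge d_0$, then $c\le\psi(x)\le1$. In this case, (a) follows from Lemma \ref{lem:pos}(a) applied to $-u$. For (b) we apply Lemma \ref{lem:pos}(b) in $B_{d_0}(x)$ to $u-c\|u\|_1$, with $c$ small.
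\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $S=1$. Lemma \ref{lem:pos}(a), applied to $\pm u$, gives $|u|\le C$ in $B_{3/4}$. Statements about $u^-$ follow from those about $u^+$ by passing to $-u$ and $\tilde I$.

\emph{Step 1: Expansion at a boundary point.} Let $z\in\partial\Omega\cap B_{3/4}$, and let $p_k,g_k$ be given by Proposition \ref{prop:osc}. By \eqref{eq:gk},
\[
\sum_{j\ge k}g_j\le C\vartheta^{k/2}+C\sum_{j\ge k/2}\delta_j\le\eta(\theta^k).
\]
So $p_k$ converges at this rate. By \eqref{eq:sand} and \eqref{eq:noshift}, there is $q(z)\in[0,C]$ such that
\begin{equation}\label{eq:exp}
\Big|\frac{u^+(x)}{b_z((x-z)\cdot\nu(z))}-q(z)\Big|\le\eta(|x-z|)\qquad\text{for }x\in\mathcal C_z .
\end{equation}
Put $h=u^+/\psi$. By \eqref{eq:psi} and \eqref{eq:exp}, if $x\in\Omega\cap B_{5/8}$ has $d(x)<d_0$ and nearest boundary point $z$, then
\begin{equation}\label{eq:hq}
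|h(x)-q(z)|\le\eta(d(x)).
\end{equation}
In particular, $h\le C$ in $\Omega\cap B_{5/8}$.

\emph{Step 2: Continuity of $q$.} Let $z,z'\in\partial\Omega\cap B_{3/4}$, with $r=|z-z'|$ small, and put $x=z+4r\nu(z)$. By \eqref{eq:dom}, $(x-z')\cdot\nu(z')=4r(1+O(\omega(r)))$. Hence $x\in\mathcal C_z\cap\mathcal C_{z'}$. By \eqref{eq:lip} and \eqref{eq:bx}, the ratio of the denominators in \eqref{eq:exp} for $z$ and $z'$ differs from $1$ by at most $\eta(r)$. Therefore
\begin{equation}\label{eq:q}
|q(z)-q(z')|\le\eta(|z-z'|).
\end{equation}

\emph{Step 3: Proof of (a).} Let $x,x'\in\Omega\cap B_{1/2}$, with $\rho=|x-x'|$ small and $d(x)\ge d(x')$. If $d(x)\le\rho^{s/4}$, then the nearest boundary points are at distance at most $3\rho^{s/4}$. So \eqref{eq:hq} and \eqref{eq:q} give $|h(x)-h(x')|\le\eta(\rho)$.

If $d(x)>\rho^{s/4}$, we apply Lemma \ref{lem:int} with $\beta=s$ in $B_{d(x)/4}(x)$. This gives $|u(x)-u(x')|\le C(\rho/d(x))^s$. Moreover, $\psi(x)\ge c\,d(x)$ by \eqref{eq:growth}, and by \eqref{eq:lip} and \eqref{eq:bx},
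\[
|\log(\psi(x')/\psi(x))|\le C\rho/d(x)+C\delta(\rho)(1+|\log\rho|)\le\eta(\rho).
\]
Hence
\[
|h(x)-h(x')|\le\frac{|u(x)-u(x')|}{\psi(x)}+h(x')\Big|\frac{\psi(x')}{\psi(x)}-1\Big|\le C\rho^{s/2}+\eta(\rho).
\]
So $h$ has modulus of continuity $\eta$ in $\Omega\cap B_{1/2}$, which proves (a).

\emph{Step 4: Proof of (b).} The function $b^*$ is nondecreasing and satisfies \eqref{eq:growth}. By \eqref{eq:exp} for $\pm u$, we have $|u|\le Cb^*(d)$ in $B_{5/8}$. This proves the claim when $|x-x'|\ge d(x)/8$.

Otherwise put $r=d(x)/4$. For $y\in B_{5/8}$ we have $|u(y)|\le Cb^*(r)(1+|y-x|/r)^{\beta_2}$. Hence
\[
\|u(x+\cdot)\|_r+Fr^{2s}\le Cb^*(r)+Cr^{2s}\le Cb^*(r).
\]
Lemma \ref{lem:int} with $\beta=\beta_2$ and \eqref{eq:growth} now give
\[
|u(x)-u(x')|\le Cb^*(r)\big(|x-x'|/r\big)^{\beta_2}\le Cb^*(|x-x'|).\qedhere
\]
\end{proof}

\section{Scale invariant classes}\label{sec:class}

This last section contains the applications.

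\subsection{Power profiles and $C^s$ regularity}

\begin{proof}[Proof of Corollary \ref{cor:pucci}]
By \eqref{eq:growth}, $b^*(r)\le Cr^{\beta_1}$ for $r\le1$, so $u\in C^{\beta_1}(B_{1/2})$. Suppose that $J$ commutes with dilations, that is, $J(v(r\,\cdot))=r^{2s}(Jv)(r\,\cdot)$. Then uniqueness of the profile gives $b(rt)=b(r)b(t)$. Hence $b=\mathsf p_\beta$, and $\beta\in[\beta_1,\beta_2]$ by \eqref{eq:growth}. The continuity of $\beta^\pm$ follows from \eqref{eq:bx}. For $I=M^+$ we have $\tilde I=M^-$, and the profiles are given by \eqref{eq:beta}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mono}]
The function $h\mapsto\D\mathsf p_s(1,h)$ is nonpositive on $(0,h_s]$ and nonnegative on $[h_s,\infty)$, where $h_s=2^{1/s}-1$. So for nonincreasing $f:(0,\infty)\to[\lambda,\Lambda]$, \eqref{eq:root} gives
\[
\int_0^\infty\D\mathsf p_s(1,h)\frac{f(h)}{h^{1+2s}}\dd h=\int_0^\infty\D\mathsf p_s(1,h)\frac{f(h)-f(h_s)}{h^{1+2s}}\dd h\le0 .
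\]
In polar coordinates, this shows that $L(x\cdot\nu)_+^s\le0$ in $\{x\cdot\nu>0\}$ for each of the linear operators with coefficient $a_{ij}(z,\cdot)$. The same inequality follows for $J=I_z$ and for $J=\tilde I_z$. Lemma \ref{lem:pos}(b), applied in $B_2$ to $A(x\cdot\nu)_+^s-b_{J,\nu}(x\cdot\nu)$ with a large universal $A$, gives $b_{J,\nu}(t)\le At^s$ for $t\le1$. We conclude by Theorem \ref{thm:main}(b).
\end{proof}

\subsection{Maximality of the stable class}

We first determine the linear operators that have a power as a profile.

\begin{lemma}\label{lem:rigid}
Let $L\in\cL_0$. Suppose that for every $\nu\in\mathbb S^{n-1}$ there is $\beta\in(0,2s)$ with $L(x\cdot\nu)_+^\beta=0$ in $\{x\cdot\nu>0\}$. Then $L\in\cL_*$.
\end{lemma}

\begin{proof}
Let $a$ be the coefficient of $L$, and fix $\nu$. For $\xi\in\R$ put
\[
f(\xi)=a^\nu(e^\xi),\qquad k(\xi)=\D\mathsf p_\beta(1,e^\xi)\,e^{-2s\xi}.
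\]
The function $f$ lies between two positive constants, and $k$ decays exponentially at $\pm\infty$. By \eqref{eq:1d}, the assumption reads
\begin{equation}\label{eq:conv}
\int_\R k(\xi)f(\xi+\tau)\dd\xi=0\qquad\text{for all }\tau\in\R .
\end{equation}
We average over $\tau\in[-T,T]$. The mean of $f$ over $[\xi-T,\xi+T]$ differs from its mean over $[-T,T]$ by at most $C|\xi|/T$, and the latter mean is bounded below. Letting $T\to\infty$, we get $\int k=0$. So $\beta=s$ by \eqref{eq:root}.

Next we compute the Fourier transform of $k$. The function
\[
\Phi(z)=\int_0^\infty\D\mathsf p_s(1,h)\,h^{-1-z}\dd h
\]
is holomorphic in the strip $s<\operatorname{Re}z<2$. For $s<\operatorname{Re}z<1$, an integration by parts and Euler's Beta integrals give
\begin{align*}
\Phi(z)&=\frac sz\Big(\int_0^\infty(1+h)^{s-1}h^{-z}\dd h-\int_0^1(1-h)^{s-1}h^{-z}\dd h\Big)\\
&=\frac sz\,\Gamma(1-z)\Big(\frac{\Gamma(z-s)}{\Gamma(1-s)}-\frac{\Gamma(s)}{\Gamma(1+s-z)}\Big)\\
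&=\frac{2\,\Gamma(1+s)}{\pi z}\,\Gamma(z-s)\,\Gamma(1-z)\cos\frac{\pi z}2\,\sin\frac{\pi(2s-z)}2 .
\end{align*}
In the last line we used the reflection formula. The identity extends to the whole strip. There, $\Gamma(1-z)\cos(\pi z/2)$ has a removable singularity at $z=1$ and no zeros. Hence the smooth function
\[
\int_\R k(\xi)e^{\mathrm i\tau\xi}\dd\xi=\Phi(2s-\mathrm i\tau),\qquad\tau\in\R,
\]
vanishes only at $\tau=0$. By \eqref{eq:conv}, the Fourier transform of $f$ is supported at the origin. Thus $f$ is a polynomial, and since it is bounded, it is constant almost everywhere.

So $a^\nu$ is constant for every $\nu$. By \eqref{eq:1d}, the symbol $\int(1-\cos(\zeta\cdot y))a(y)\dd\mu(y)$ is then homogeneous of degree $2s$ in $\zeta$. Therefore $a(r\,\cdot)$ and $a$ have the same symbol for every $r>0$. By uniqueness of the L\'evy--Khintchine representation, $a(r\,\cdot)=a$ almost everywhere. By Fubini's theorem, $a$ agrees almost everywhere with a function that is homogeneous of degree zero.
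\end{proof}

For the implication from (iii) to (i) we use one result on linear equations. By \cite[Theorem 1.4]{RW24}, for $L\in\cL_0$ and $\nu\in\mathbb S^{n-1}$ there is a continuous weak solution of $Lv=0$ in $\{x\cdot\nu>0\}$ that is comparable to $(x\cdot\nu)_+^s$ in $\R^n$. Its mollifications are classical solutions in smaller half-spaces, so $v$ is a viscosity solution by (V3). By Proposition \ref{prop:close},
\begin{equation}\label{eq:RW}
c\,t^s\le b_{L,\nu}(t)\le Ct^s\qquad\text{for all }t>0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:class}]
The operators $M_\cL^\pm$ are of the form \eqref{eq:I} and commute with dilations. As in the proof of Corollary \ref{cor:pucci}, their profiles in direction $\nu$ are powers $t_+^{\beta_\pm(\nu)}$. The functions $u_1,u_2$ in (ii) exist and are nonnegative by (V1) and (V2). They are positive in $B_1$, since the equation cannot hold at an interior zero. Near $z=-\nu\in\partial B_1$, the ball has the form \eqref{eq:dom} after a rigid motion and a dilation. Theorem \ref{thm:hopf} therefore gives
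\begin{equation}\label{eq:tors}
u_1(z+t\nu)\asymp t^{\beta_+(\nu)},\qquad u_2(z+t\nu)\asymp t^{\beta_-(\nu)}
\end{equation}
for small $t>0$, uniformly in $\nu$.

(i)$\Rightarrow$(ii), (iii). If $L\in\cL_*$, then $a^\nu$ is constant, and $L(x\cdot\nu)_+^s=0$ in $\{x\cdot\nu>0\}$ by \eqref{eq:root}. So all the profiles involved equal $\mathsf p_s$. Now (ii) follows from \eqref{eq:tors}, and (iii) from Theorem \ref{thm:main}(a).

(ii)$\Rightarrow$(i). By \eqref{eq:tors}, $\beta_+(\nu)=\beta_-(\nu)=:\beta$ for every $\nu$. Hence $(x\cdot\nu)_+^\beta$ is annihilated in $\{x\cdot\nu>0\}$ by both $M^+_\cL$ and $M^-_\cL$, and so by every $L\in\cL$. Lemma \ref{lem:rigid} gives (i).

(iii)$\Rightarrow$(i). Fix $L\in\cL$ and $\nu$. Let $b=b_{L,\nu}$, and let $w_R$ be the solution of \eqref{eq:wR} for the one-dimensional operator induced by $L$. The function $u(x)=w_R(Rx\cdot\nu)$ satisfies $0\le u\le1$ and $\|u\|_1\ge c$. It solves $L_Ru=0$ in $B_1\cap\{x\cdot\nu>0\}$, where $L_R\in\cL$ has coefficient $a(R\,\cdot)$. By (iii),
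\[
\Big|\frac{w_R(t)}{t^s}-\frac{w_R(t')}{(t')^s}\Big|\le CR^{-s-\eps}|t-t'|^\eps\qquad\text{for }0<t,t'<R/2 .
\]
The profile of $L_R$ is $b(R\,\cdot)/b(R)$. So Theorem \ref{thm:hopf}(b) at the point $\nu/R$ and \eqref{eq:RW} give $w_R(1)\ge c/b(R)\ge cR^{-s}$. We divide by $w_R(1)$ and let $R\to\infty$ along the sequence used in Proposition \ref{prop:profile}. It follows that $b(t)/t^s$ is constant. Thus $L(x\cdot\nu)_+^s=0$ in $\{x\cdot\nu>0\}$ for every $\nu$, and Lemma \ref{lem:rigid} gives $L\in\cL_*$.
\end{proof}

\end{document}
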